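# How badly partitionability fails: square-root Stanley depth, spheres, and posets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Cohen–Macaulay complexes of depth $d$ and Stanley depth $O(\sqrt d)$, which is the smallest possible order. We also construct monomial ideals with unbounded depth and bounded Stanley depth. In dimension three we construct a ball, a sphere and a Cohen–Macaulay order complex that are not partitionable. Finally, we prove that every two-dimensional Cohen–Macaulay complex is partitionable.

## 1. Introduction

A pure simplicial complex is *partitionable* if its set of faces is a disjoint union of intervals $[R_F,F]$, one for each facet $F$.

Let $S$ be a polynomial ring over a field $\Bbbk$, and let $M$ be a monomial ideal or a quotient of $S$ by one. A *Stanley decomposition* partitions the monomial basis of $M$ into finitely many pieces $\mu\cdot\{\text{monomials in }Z\}$, where $\mu$ is a monomial and $Z$ is a set of variables. The *Stanley depth* $\operatorname{sdepth}M$ is the maximum of $\min|Z|$ over all such decompositions. The depth and Stanley depth of a complex are those of its Stanley–Reisner ring. A Cohen–Macaulay (CM) complex of dimension $d-1$ has depth $d$, and it is partitionable exactly when its Stanley depth is $d$ [HJY].

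### Previous results

Duval, Goeckner, Klivans and Martin [DGKM] found a non-partitionable CM complex, of depth $4$ and Stanley depth $3$. This disproved Stanley's partitionability conjecture and his conjecture that $\operatorname{sdepth}\ge\operatorname{depth}$. Juhnke-Kubitzke and Venturello [JV] found a balanced example. To my knowledge these are the strongest known counterexamples, and the following questions have remained open.

- Is $\operatorname{sdepth}S/I\ge\operatorname{depth}S/I-1$, as conjectured by Katthän [K]?
- Does Stanley's inequality $\operatorname{sdepth}J\ge\operatorname{depth}J$ hold for monomial ideals $J$? See [KY].
- Is every simplicial ball partitionable [DGKM, Question 4.1]? Is every simplicial sphere?
- Is the order complex of every CM poset partitionable, as conjectured by Garsia [G, Remark 5.2]?
- Is every two-dimensional CM complex partitionable? This is raised in [DGKM] and again, in October 2026, in [W, §6].

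### New results

We answer all of these questions. Below, $C$ and $c$ are positive absolute constants.

**Theorem 1.** For every $d\ge1$ there is a $(d-1)$-dimensional complex $\Delta$, CM over every field, with
$$\operatorname{sdepth}\Delta\le C\sqrt d .$$
This order is optimal: every pure $(d-1)$-dimensional complex has Stanley depth at least $c\sqrt d$.

The lower bound is a quick consequence of a theorem of Fløystad and Herzog [FH]. The upper bound is new.

**Theorem 2.** For every $d\ge1$ there are, in suitable polynomial rings over any field:

(a) monomial ideals $I,J$ such that $S/I$ and $J$ both have depth at least $d$ and Stanley depth at most $C$;

(b) a squarefree monomial ideal of depth at least $d$ and Stanley depth at most $C\sqrt d$.

**Theorem 3.** There are non-partitionable three-dimensional complexes of each of the following kinds:

(a) a constructible ball with $18$ vertices and $52$ facets;

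(b) a sphere;

(c) the order complex of a poset with $122$ elements that is CM over every field.

By (b), Stanley's inequality fails for Gorenstein Stanley–Reisner rings. Links of partitionable complexes are partitionable, so cones and suspensions give balls, spheres and posets in all higher dimensions. Dimension three cannot be lowered:

**Theorem 4.** Every two-dimensional complex that is CM over some field is partitionable.

We repeatedly use the idea, from [DGKM], of gluing many copies of a configuration and applying the pigeonhole principle. The local configurations in §4.1 and §5 come from the proof of their Theorem 3.3 and from the complex in their Remark 3.6, respectively.

## 2. Facts used

**(F1)** [HVZ] The Stanley depth of a complex is the maximum of $\min|G|$ over all partitions of its faces into intervals $[R,G]$. The same holds for a squarefree monomial ideal, using the supports of its squarefree monomials.

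**(F2)** By the depth lemma [BH, Proposition 1.2.9], for complexes $\Delta_1,\Delta_2$ and nonzero monomial ideals $J_1,J_2$,
$$\operatorname{depth}(\Delta_1\cup\Delta_2)\ge\min\{\operatorname{depth}\Delta_1,\operatorname{depth}\Delta_2,\operatorname{depth}(\Delta_1\cap\Delta_2)+1\},$$
$$\operatorname{depth}(J_1+J_2)\ge\min\{\operatorname{depth}J_1,\operatorname{depth}J_2,\operatorname{depth}(J_1\cap J_2)-1\}.$$
The first inequality holds equally for the quotients by arbitrary monomial ideals $I_1\cap I_2$, $I_1$, $I_2$ and $I_1+I_2$.

**(F3)** [BH, Exercise 5.1.23] If $\operatorname{depth}\Delta\ge m$, then the faces of size at most $m$ form a CM complex of dimension $m-1$.

**(F4)** [FH, §3] A nonzero squarefree monomial ideal in $d$ variables has Stanley depth at least $c\sqrt d$.

**(F5)** [AP, Theorem 2] If a finite simplicial complex embeds piecewise linearly in a PL manifold, then some triangulation of that manifold contains it as a subcomplex.

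## 3. Proofs of Theorems 1 and 2

We first construct a finite set of lattice points that is assembled from cylinders but cannot be fractionally tiled by coordinate lines. We then replace each coordinate by a large block of variables. The cylinders give large depth, while large Stanley depth would produce a tiling by lines.

### 3.1 Down-sets and lines

Consider a box $\Omega=\{0,\dots,g\}^V$ with the coordinatewise order. A *$v$-line* is a set of $g+1$ points that agree outside the coordinate $v$. A *cylinder* is a nonempty down-set that is a union of $v$-lines for a single $v$.

The *good* down-sets form the smallest family that contains the cylinders and satisfies:

> if $D_1$, $D_2$ and $D_1\cap D_2$ are good, then $D_1\cup D_2$ is good.

A *line tiling* of $Q\subseteq\Omega$ is a family of functions $f_v:\Omega\to[0,1]$, for $v\in V$, such that $f_v$ is constant on $v$-lines and $\sum_v f_v=1_Q$. Note that $f_v$ vanishes on every $v$-line not contained in $Q$.

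**Lemma 3.1.** Let $U=\{0,\dots,7,y\}$. There are good down-sets $A\subset X\subset\{0,1,2\}^U$ such that $X\setminus A$ has no line tiling.

*Proof.* Write $\langle w\rangle=\{u:u\le w\}$. This is a cylinder if some coordinate of $w$ equals $2$. Put
$$s=e_0+\dots+e_7,\qquad p=e_4+e_5+e_6,\qquad q=e_1+e_2+e_3,$$
and define
$$X_1=\bigcup_{i=0}^6\langle s+e_i+e_{i+1}\rangle,\qquad X_2=\bigcup_{i=0}^6\langle 2e_i+2e_{i+1}+2e_y\rangle,\qquad X=X_1\cup X_2,$$
$$A=\langle2e_0+2e_y\rangle\cup\langle2e_7+2e_y\rangle\cup\langle2e_0+p\rangle\cup\langle2e_7+q\rangle\subset X .$$

For $i\ge1$, term $i$ of $X_1$ meets the earlier terms in the cylinder $\langle s+e_i\rangle$. So $X_1$ is good. In the same way, $X_1\cap X_2=\bigcup_i\langle2e_i+2e_{i+1}\rangle$ is good. Since $X_2$ is a cylinder, $X$ is good.

The first two terms of $A$ together form a cylinder. The third and fourth terms meet their predecessors in $\langle2e_0\rangle$ and $\langle2e_7\rangle$. So $A$ is good.

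Suppose that $(f_v)$ is a line tiling of $X\setminus A$. Let $u$ be a $0/1$ vector supported in $\{1,\dots,6\}$ with at least three ones. Write $u^i$ for $u$ with coordinate $i$ reset to $2$, and define $u^{i,i+1}$ likewise. Set
$$h_i(u)=f_{i-1}(u^i)\quad(1\le i\le7),\qquad h_0(u)=0,\qquad h_8(u)=1 .$$

The point $u^{i,i+1}$ lies in $X\setminus A$, and only its lines in directions $i$ and $i+1$ lie in $X$. Hence $f_{i+1}(u^i)=1-h_{i+1}(u)$ for $0\le i\le6$. Through $u^i$, only the lines in directions $i-1,i,i+1$ can lie in $X$. Summing the $f_v$ at $u^i$ therefore gives
$$f_i(u)=h_{i+1}(u)-h_i(u)\qquad\text{whenever }0\le i\le7\text{ and }u^i\notin A.\tag{1}$$
This always applies for $1\le i\le6$, so $h_1(u)\le\dots\le h_7(u)$.

All $f_v$ vanish at $p$ and $q$, because these points lie in $A$. Since $p^7\notin A$ and $q^0\notin A$, equation (1) gives $h_1(p)=h_8(p)=1$ and $h_6(q)=h_0(q)=0$. By definition, $h_i(u)$ does not depend on $u_i$. Therefore
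$$\begin{aligned}1=h_1(p)&=h_1(p+e_1)\le h_2(p+e_1+e_2)\le h_3(p+q)\\&\le h_4(q+e_5+e_6)\le h_5(q+e_6)\le h_6(q)=0,\end{aligned}$$
a contradiction. ∎

**Lemma 3.2.** For some finite $V$, there is a good down-set $D\subset\{0,1,2,3\}^V$ with no line tiling.

*Proof.* Consider the families $(f_v)_{v\in U}$ of functions $\{0,1,2\}^U\to[0,1]$, with $f_v$ constant on $v$-lines, whose sum is $1$ on $X\setminus A$ and $0$ outside $X$. They form a compact set. By Lemma 3.1, there is $\varepsilon>0$ such that every such family satisfies
$$\sum_{u\in A}\sum_{v\in U}f_v(u)\ge\varepsilon.\tag{2}$$
Fix an integer $N>|A|/\varepsilon$.

For $Y\subseteq\{0,1,2\}^U$, let $Y^+$ consist of the points of $\{0,1,2,3\}^U$ that land in $Y$ when every $3$ is replaced by $2$. This operation preserves cylinders, unions and intersections. So $X^+$ and $A^+$ are good.

Let $V$ consist of $N$ copies $U_1,\dots,U_N$ of $U$ and one further coordinate. For $1\le i\le N$ put
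$$B_i=A^{i-1}\times A^+\times A^{N-i},\qquad D_i=A^{i-1}\times X^+\times A^{N-i}\times\{0\}.$$
Let
$$D_0=(B_1\cup\dots\cup B_N)\times\{0,1,2,3\},\qquad D=D_0\cup\dots\cup D_N.$$
The set $D_0$ is a cylinder. Taking the product with a fixed nonempty down-set preserves goodness. So each $D_i$ is good, and it meets $D_0\cup\dots\cup D_{i-1}$ in the good set $B_i\times\{0\}$. Thus $D$ is good.

Suppose that $(f_v)$ is a line tiling of $D$. Fix $i$, fix a point of $A$ in each of the other $N-1$ factors, and set the last coordinate to $0$. Let the $i$th factor range over $\{0,1,2\}^U$. This slice meets $D$ in a copy of $X$.

At a point of $X\setminus A$ in the slice, raising any coordinate outside $U_i$ to $3$ leaves $D$. Hence only the $f_v$ with $v\in U_i$ can be nonzero there, and their restrictions to the slice satisfy (2). Summing (2) over all $N|A|^{N-1}$ slices gives
$$N|A|^{N-1}\varepsilon\le\sum_{u\in A^N\times\{0\}}\ \sum_{v\in V}f_v(u)=|A|^N,$$
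contrary to the choice of $N$. ∎

Fix this $D$, and put $n=|V|$ and $\Omega=\{0,1,2,3\}^V$. Let $\mathbf 1$ be the all-ones vector. The reflection $D^*=\{3\cdot\mathbf1-u:u\in D\}$ is an up-set with no line tiling.

**Lemma 3.3.** There are a positive integer $L$ and a number $\delta\in(0,1)$ with the following property. For $E\in\{D,D^*\}$ and any integer $K$, there are no functions
$$F_v:\{K-L,\dots,K+L+3\}^V\to[0,1]\qquad(v\in V)$$
such that

(i) $\sum_vF_v(K\mathbf1+u)=1_E(u)$ for all $u\in\Omega$, and

(ii) $F_v(\mathbf j-e_v)+F_v(\mathbf j+e_v)\ge(2-\delta)F_v(\mathbf j)$ wherever these values are defined.

*Proof.* By compactness and Lemma 3.2, there is $\eta>0$ with this property: whenever functions $f_v:\Omega\to[0,1]$ sum to $1_E$, some difference $|f_v(u+e_v)-f_v(u)|$ exceeds $\eta$. Choose $L$ and $\delta$ with $1/L+L\delta\le\eta$.

Suppose the $F_v$ exist. By (ii), their second differences in direction $v$ are at least $-\delta$. Let $\theta$ be a first difference of $F_v$ in direction $v$ inside $K\mathbf1+\Omega$. The $L$ consecutive differences starting with $\theta$ are each at least $\theta-L\delta$, and their sum is at most $1$. The $L$ consecutive differences ending with $\theta$ are each at most $\theta+L\delta$, and their sum is at least $-1$. Thus $|\theta|\le1/L+L\delta\le\eta$. Together with (i), this contradicts the choice of $\eta$. ∎

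### 3.2 The ideals and their depth

Let $S$ have $n$ blocks of $m$ variables, indexed by $V$. For a monomial $\mu$, define $\mathbf j(\mu)\in\mathbb N^V$ in one of two ways:

- in the *ordinary version*, $j_v$ is the degree of $\mu$ in block $v$;
- in the *squarefree version*, $j_v$ is the number of variables of block $v$ dividing $\mu$.

Fix $K\ge L$, with $K+3\le m$ in the squarefree version. Define $\ell(\mu)\in\Omega$ by
$$\ell(\mu)_v=\min\{3,\max\{0,j_v(\mu)-K\}\}.$$
For a nonempty down-set $Y\subseteq\Omega$, put
$$I(Y)=\operatorname{span}\{\mu:\ell(\mu)\notin Y\},\qquad J(Y)=\operatorname{span}\{\mu:3\cdot\mathbf1-\ell(\mu)\in Y\}.$$
These are monomial ideals, with $I(Y)\ne S$ and $J(Y)\ne0$. In the squarefree version they are squarefree.

**Lemma 3.4.** In both versions, $\operatorname{depth}S/I(D)\ge m$ and $\operatorname{depth}J(D)\ge m-c_0$, where $c_0$ depends only on $D$.

*Proof.* If $Y$ is a cylinder in direction $v$, the minimal generators of $I(Y)$ and $J(Y)$ involve no variable of block $v$. So $S/I(Y)$ and $J(Y)$ have depth at least $m$.

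The map $I$ turns unions into intersections and intersections into sums. The map $J$ turns unions into sums and preserves intersections. Apply (F2) along a fixed construction of $D$ from cylinders, and let $c_0$ be the number of union steps. ∎

### 3.3 Proof of Theorem 2(a)

Use the ordinary version with $m=d+c_0$ and $K=L+\lceil2m/\delta\rceil$. By Lemma 3.4, it suffices to show that $S/I(D)$ and $J(D)$ have Stanley depth at most $n$.

Suppose one of them has a Stanley decomposition with all $|Z|>n$. Assign each piece to a block $v$ that contains $t\ge2$ variables of its set $Z$. Let $F_v(\mathbf j)$ be the fraction of the monomials of $S$ with block degrees $\mathbf j$ that lie in pieces assigned to $v$. Then condition (i) of Lemma 3.3 holds, with $E=D$ or $E=D^*$ respectively.

Fix all block degrees except $j=j_v$. The contribution of one piece to $F_v$ is a nonnegative constant times
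$$a_j=b_j\Big/\binom{j+m-1}{m-1},\qquad\text{where }\ \sum_jb_jz^j=\frac{z^r}{(1-z)^t}$$
for some $r\ge0$. Since $t\ge2$, the sequence $(b_j)$ is convex. For $j\ge2m/\delta$ we get
$$a_{j-1}+a_{j+1}\ge2b_j\Big/\binom{j+m}{m-1}=2\,\frac{j+1}{j+m}\,a_j\ge(2-\delta)a_j .$$
Summing over the pieces gives (ii), contradicting Lemma 3.3. ∎

### 3.4 Proofs of Theorem 1 and Theorem 2(b)

Use the squarefree version with $K=L+\lceil\sqrt m\rceil$. Take $m$ large enough that
$$[K-L,K+L+3]\subseteq[\sqrt m,2\sqrt m]\qquad\text{and}\qquad 2n\sqrt m\le m .$$
Let $\Delta$ consist of the faces of size at most $m$ in the complex with Stanley–Reisner ideal $I(D)$. By Lemma 3.4 and (F3), $\Delta$ is CM of dimension $m-1$ over every field.

Put $M=3/\delta$. We claim that both $\Delta$ and $J(D)$ have Stanley depth less than $n(M+2)\sqrt m$.

Otherwise, (F1) gives a partition into intervals $[R,G]$ with all $|G|\ge n(M+2)\sqrt m$. Assign each interval to a block $v$ containing $t\ge(M+2)\sqrt m$ elements of $G$. Let $F_v(\mathbf j)$ be the fraction of the sets of variables with block counts $\mathbf j$ that lie in intervals assigned to $v$. Sets with counts in $K\mathbf1+\Omega$ have size at most $m$, so the truncation does not affect them. Hence (i) holds.

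Fix all counts except $j=j_v\in[\sqrt m,2\sqrt m]$. Consider an interval assigned to $v$, and let $r$ be the number of elements of $R$ in block $v$. Its contribution to $F_v$ is a nonnegative constant times
$$a_j=\binom{t-r}{j-r}\Big/\binom mj .$$
We show that $a_{j-1}+a_{j+1}\ge(2-\delta)a_j$. This is clear if $j<r$, since then $a_j=0$. Otherwise put
$$i=j-r+1,\qquad \rho_j=\frac{(t-j)(j+1)}{m-j}.$$
Then $a_{j+1}/a_j=\rho_j/i$ and $a_{j-1}/a_j=(i-1)/\rho_{j-1}$. Since $t-j\ge M\sqrt m$ and $j\ge\sqrt m$, we have
$$\rho_{j-1}\ge M,\qquad\frac{\rho_j}{\rho_{j-1}}\ge\frac{t-j}{t-j+1}\ge1-\frac1M .$$
The arithmetic–geometric mean inequality now gives
$$\frac{a_{j-1}+a_{j+1}}{a_j}=\frac{\rho_j}i+\frac i{\rho_{j-1}}-\frac1{\rho_{j-1}}\ge2\sqrt{1-\frac1M}-\frac1M\ge2-\frac3M=2-\delta .$$
So (ii) holds, contradicting Lemma 3.3. This proves the claim.

Taking $m=d$ gives the upper bound in Theorem 1 for large $d$. Taking $m=d+c_0$ gives Theorem 2(b) for large $d$. The finitely many remaining values of $d$ are covered by enlarging $C$.

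For the lower bound, order the facets of a pure $(d-1)$-dimensional complex arbitrarily. The subsets of a facet that lie in no earlier facet form a nonempty up-set in a Boolean lattice of rank $d$. By (F4) and (F1), this up-set splits into intervals whose tops have size at least $c\sqrt d$. Together these intervals partition the complex. ∎

## 4. A ball and a sphere

Given a partitioning, write $I_F=[R_F,F]$. Each $I_F$ is closed under intersection.

### 4.1 Proof of Theorem 3(a)

Take vertices $v$, $o$, and $a_i,p_i,q_i,r_i$ for $i\in\mathbb Z/3$. For a given $i$, abbreviate $a_i,a_{i+1},p_i,q_i,r_i$ to $a,b,p,q,r$. Build a complex $W$ from the following $26$ tetrahedra, in order. Brackets show the unique minimal new face.

1. $va_0a_1a_2$.
2. For each $i$: $vabq\ [q]$, $\ abpq\ [p]$, $\ vapq\ [vp]$, $\ vapr\ [r]$, $\ vpqr\ [qr]$.
3. $oa_0a_1a_2\ [o]$.
4. For each $i$: $oabp\ [op]$, $\ oapr\ [or]$.
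5. For each $i$: $obpr_{i+1}\ [pr_{i+1}]$.

Each tetrahedron after the first is attached along one or two boundary triangles. So $W$ is a shellable PL $3$-ball.

The subcomplex $Y$ induced on the ten vertices $o,p_i,q_i,r_i$ has facets
$$op_ir_i,\qquad op_ir_{i+1},\qquad p_iq_ir_i\qquad(i\in\mathbb Z/3).$$
It is a cone over a hexagon with three triangles attached along alternate sides, hence a disc. Each of its triangles lies in just one facet of $W$, so $Y\subset\partial W$.

Glue $W$ to a second copy $W'$ along $Y$. Since $Y$ is induced, the result $B$ is a simplicial complex. It is a $3$-ball with $18$ vertices and $52$ facets. It is constructible because $W$, $W'$ and $Y$ are shellable.

Suppose that $B$ has a partitioning. For each $i$, consider the group of four facets
$$abpq,\quad vapq,\quad vapr,\quad vpqr .$$
We claim that one of their intervals contains the edge $pq$ or the vertex $v$.

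Assume that none contains $pq$. The triangle $bpq$ lies only in $abpq$, so it belongs to $I_{abpq}$. Then $apq\notin I_{abpq}$, because $apq\cap bpq=pq$. The only other facet containing $apq$ is $vapq$, so $apq\in I_{vapq}$. It follows that $vp\notin I_{vapq}$, since otherwise this interval would contain $p$ and hence $pq$.

The only other facets containing $vp$ are $vapr$ and $vpqr$. These are also the only facets containing $vr$. So the intervals containing $vp$ and $vr$ both contain $vpr$, and they coincide. That interval contains $vp\cap vr=v$, proving the claim.

The same argument applies in $W'$. Thus each of six disjoint groups of facets covers one of the five faces
$$v,\quad v',\quad p_0q_0,\quad p_1q_1,\quad p_2q_2 .$$
This contradicts the disjointness of the intervals. ∎

### 4.2 Proof of Theorem 3(b)

**Sources and sinks.** Consider a partitioning of a triangulated $3$-sphere. Call a facet $F\supseteq\sigma$ a *source* of $\sigma$ if $R_F\subseteq\sigma$, and a *sink* of $\sigma$ if $F\setminus R_F\subseteq\sigma$.

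Every face has exactly one source, by the definition of a partitioning. It also has exactly one sink. Indeed, the link of $\sigma$ is a sphere, so
$$\sum_{\tau\supseteq\sigma}(-1)^{4-|\tau|}=1 .$$
The faces in this sum are partitioned by the intervals $[R_F\cup\sigma,F]$ with $F\supseteq\sigma$. Such an interval contributes $1$ if $F$ is a sink of $\sigma$, and $0$ otherwise.

**A building block.** Let $H$ be the boundary of the icosahedron, with $12$ vertices, $30$ edges and $20$ triangles. Take the vertices of $H$, a new vertex $w$, and one new vertex, called a *pole*, for each triangle of $H$. For each edge $xy$ of $H$, let $s,t$ be the poles of its two triangles, and form the *triple* of tetrahedra
$$stwx,\qquad stwy,\qquad stxy .$$
Let $\Gamma$ be the complex generated by these $30$ disjoint triples. Call the $12$ edges $wx$ its *spokes*.

The triangles $stx$ form a $2$-sphere, obtained from $H$ by subdividing every triangle at its pole and flipping every original edge. The tetrahedra containing $w$ form the cone over this sphere. Each $stxy$ is then attached along the two boundary triangles $stx$ and $sty$. So $\Gamma$ is a PL $3$-ball, with all poles on its boundary.

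**The sphere.** Number the poles $1,\dots,20$. Take $529$ copies $\Gamma_{\alpha,\beta}$ of $\Gamma$, indexed by $(\alpha,\beta)\in(\mathbb Z/23)^2$. Identify pole $s$ of $\Gamma_{\alpha,\beta}$ with the element $(s,\alpha+\beta s)$ of $\{1,\dots,20\}\times\mathbb Z/23$. Two copies share at most one vertex, so their union $\Lambda$ is a simplicial complex. It has $460$ poles.

To embed $\Lambda$ in $\mathbb R^3$, choose points in general position: one for each pole, and a centre for each copy. The segments from each centre to its $20$ poles meet only at common endpoints. Around each centre take a small tetrahedron $\tau$, and form the union of the convex hulls $\operatorname{conv}(\tau\cup\{s\})$ over its poles $s$.

This union is a polyhedron whose boundary meets each ray from the centre exactly once, so it is a PL ball. If the tetrahedra are small enough, the poles lie on the boundaries of these balls, and distinct balls meet only at shared poles. Any bijection between finite subsets of two PL $2$-spheres extends to a PL homeomorphism of the spheres, and then of balls that they bound. So we can map each copy of $\Gamma$ onto its ball, respecting the poles. This embeds $\Lambda$ piecewise linearly.

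By (F5), some triangulation $\Sigma$ of $S^3$ contains $\Lambda$ as a subcomplex.

**The count.** Suppose that $\Sigma$ has a partitioning, and consider a triple. The link of $st$ in $\Sigma$ is a cycle containing the $3$-cycle on $w,x,y$, so it equals that cycle. The source and the sink of $st$ therefore belong to the triple. They are distinct, since a facet that was both would be contained in $st$. So one of them contains $w$, say $F=stwx$.

One of the sets $R_F$ and $F\setminus R_F$ is contained in $st$. If it equals $st$, the other equals $wx$, and $F$ is the source or sink of the spoke $wx$. Otherwise $F$ is the source or sink of the pole $s$ or the pole $t$.

Thus every triple contains the source or sink of a spoke or a pole. This gives
$$15870=30\cdot529\le2\,(12\cdot529+460)=13616,$$
a contradiction. ∎

## 5. A Cohen–Macaulay poset: proof of Theorem 3(c)

### The base poset

Let $P$ have ranks $\{a_1,a_2\}$, $\{b_1,\dots,b_4\}$, $\{c_1,\dots,c_5\}$, $\{d_1,d_2,d_3\}$, with cover relations
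$$a_1<b_1,b_2,b_4;\qquad a_2<b_1,b_3;$$
$$b_1<c_1,c_2,c_3;\quad b_2<c_1,c_3,c_4,c_5;\quad b_3<c_1,c_2;\quad b_4<c_2,c_4,c_5;$$
$$c_1<d_1,d_2;\quad c_2<d_1;\quad c_3<d_2;\quad c_4<d_1,d_3;\quad c_5<d_3.$$
Write $ijkl$ for the chain $a_ib_jc_kd_l$, with $*$ for an omitted rank. The order complex $X$ of $P$ has $21$ facets. The following list, read by rows, is a shelling, with minimal new faces in brackets.
$$\begin{array}{llll}
1111\,[\emptyset]&1112\,[d_2]&2111\,[a_2]&2112\,[a_2d_2]\\
1211\,[b_2]&1212\,[b_2d_2]&2311\,[b_3]&2312\,[b_3d_2]\\
1121\,[c_2]&2121\,[a_2c_2]&1132\,[c_3]&2132\,[a_2c_3]\\
1232\,[b_2c_3]&2321\,[b_3c_2]&1421\,[b_4]&1441\,[c_4]\\
1241\,[b_2c_4]&1243\,[d_3]&1443\,[b_4d_3]&1253\,[c_5]\\
1453\,[b_4c_5]
\end{array}$$

Consider the subsets
$$C_1=\{b_3,b_4,c_1,c_2,c_4,d_1,d_2\},\quad C_2=\{a_1,a_2,b_1,b_2,c_3\},\quad C_3=\{a_2,b_1,b_3,c_1,c_3,d_2\}.$$
All three are order-convex. Indeed, $C_2=P_{\le c_3}$ and $C_3=[a_2,d_2]$, and neither $c_3$ nor $c_5$ lies between two elements of $C_1$.

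For $T\subseteq\{1,2,3\}$, let $X_T$ be the subcomplex induced on $P\setminus\bigcup_{i\in T}C_i$. We claim that
$$\operatorname{depth}X_T\ge4-|T|.\tag{3}$$
The complex $X_\emptyset=X$ is shellable of dimension $3$. So is $X_{\{3\}}$, whose facets are the last seven above, in that order. The other cases are as follows.

| $T$ | facets of $X_T$ |
|---|---|
| $\{1\}$ | $213{*},\ 113{*},\ 123{*},\ 1253$ |
| $\{2\}$ | ${*}312,\ {*}311,\ {*}321,\ {*}421,\ {*}441,\ {*}443,\ {*}453$ |
| $\{2,3\}$ | ${*}421,\ {*}441,\ {*}443,\ {*}453$ |
| $\{1,3\}$ | $1253$ |
| $\{1,2\}$ and $\{1,2,3\}$ | ${*}{*}53$ |

In the first three rows, each facet after the first meets the earlier ones in a single edge. So the depth is at least $3$ by (F2). The last two rows are simplices, of depth $4$ and $2$. This proves (3).

### Duplication

Put $\tau(x)=\{i:x\in C_i\}$. Let $\widehat P$ consist of the pairs $(x,f)$ with $x\in P$ and $f:\tau(x)\to\{1,2,3,4\}$. Declare $(x,f)<(x',f')$ if $x<x'$ and $f,f'$ agree on $\tau(x)\cap\tau(x')$. This relation is transitive because the $C_i$ are convex. The poset $\widehat P$ has $6\cdot16+6\cdot4+2=122$ elements.

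Each $f\in\{1,2,3,4\}^3$ gives a copy of $P$ in $\widehat P$, through $x\mapsto(x,f|_{\tau(x)})$. Every chain lies in such a copy, because pairwise compatible partial functions have a common extension.

The order complex $\widehat X$ of $\widehat P$ can therefore be built in three steps. Start with $X^0=X$. Form $X^i$ by gluing four copies of $X^{i-1}$ along the subcomplex induced on the vertices lying over $P\setminus C_i$. Then $X^3=\widehat X$.

For $T\subseteq\{i+1,\dots,3\}$, define $X^i_T$ by deleting the vertices lying over $\bigcup_{j\in T}C_j$. It consists of four copies of $X^{i-1}_T$ glued along $X^{i-1}_{T\cup\{i\}}$. By (3), (F2) and induction on $i$, its depth is at least $4-|T|$. In particular $\widehat X$ has depth $4$, so it is CM over every field.

### Non-partitionability

The following four triangles of $X$ lie only in the facets shown:
$$112{*}\subset1121;\qquad 11{*}1\subset1121,\,1111;\qquad 1{*}11\subset1111,\,1211;\qquad {*}211\subset1211 .$$
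Each triangle meets all of $C_1,C_2,C_3$, so each of its lifts lies in only one of the $64$ copies of $X$. The same incidences therefore hold for the lifts in $\widehat X$. Also, different copies have different lifts of these three facets.

Suppose that $\widehat X$ has a partitioning, and work in one copy. We have $112{*}\in I_{1121}$ and ${*}211\in I_{1211}$. There are three possibilities.

- If $11{*}1\in I_{1121}$, then that interval contains $a_1b_1$.
- If $1{*}11\in I_{1211}$, then that interval contains $c_1d_1$.
- Otherwise both triangles lie in $I_{1111}$, which then contains $a_1d_1$.

So each of $64$ disjoint groups of facets covers a lift of $a_1b_1$, $c_1d_1$ or $a_1d_1$. Each of these edges meets exactly two of the $C_i$, so it has $16$ lifts. Since $48<64$, this is a contradiction. ∎

## 6. Dimension two: proof of Theorem 4

Let $\Delta$ be two-dimensional and CM over $\Bbbk$, and let $G$ be its $1$-skeleton. All homology has coefficients in $\Bbbk$. The *components* of a set of triangles are the classes of the equivalence relation generated by sharing an edge. Since $\Delta$ is CM, it is pure, its triangles form one component, and $H_1(\Delta)=0$.

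Call a pair $(A,\mathcal T)$ *admissible* if $A$ is a nonempty subgraph of $G$, $\mathcal T$ is a set of triangles of $\Delta$, and:

(a) every vertex outside $A$ lies in a triangle of $\mathcal T$;

(b) $H_1(G\cup\mathcal T,A)=0$;

(c) every component of $\mathcal T$ has an edge in $A$.

**Claim.** If $(A,\mathcal T)$ is admissible, then $(G\setminus A)\cup\mathcal T$ is a disjoint union of intervals $[R_T,T]$, one for each $T\in\mathcal T$.

The claim implies the theorem. Choose a triangle $T_0$, let $A=\partial T_0$, and let $\mathcal T$ consist of the other triangles. This pair is admissible, with (b) following from $H_1(\Delta,T_0)=0$. Adding the interval $[\emptyset,T_0]$ gives a partitioning of $\Delta$.

We prove the claim by induction on $|\mathcal T|$.

Suppose first that $A$ contains every vertex. By (b), the boundary matrix with columns $\mathcal T$ and with rows the edges outside $A$ has full row rank. A nonzero term of a nonzero maximal minor matches these edges injectively to triangles containing them. Use the intervals $[e,T]$ for matched pairs and $[T,T]$ for unmatched triangles.

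Now suppose some vertex lies outside $A$. By (a) and (c), there is a sequence of edge-adjacent triangles of $\mathcal T$ leading from an edge of $A$ to that vertex. The first triangle in the sequence with a vertex outside $A$ has the form $T=abv$, with $a,b\in A$ and $v\notin A$.

Put $\mathcal T'=\mathcal T\setminus\{T\}$ and $H=H_1(G\cup\mathcal T',A)$. The oriented edge $ab$ and the path $bv+va$ are relative cycles. Let $\alpha,\beta\in H$ be their classes. Attaching $T$ kills $H$, so $H$ is spanned by $\alpha+\beta$. In particular $\dim H\le1$.

We use the following observation. If $z$ is a $2$-chain on $\mathcal T'$ and $\mathcal C$ is a component of $\mathcal T'$, then the restriction of $\partial z$ to the edges of $\mathcal C$ is a cycle. Indeed, it equals $\partial(z|_{\mathcal C})$, because distinct components share no edge.

**Case 1: $\alpha$ is a multiple of $\beta$.** Use the interval $[v,T]$, and put $A'=A\cup\{v,av,bv\}$. We check that $(A',\mathcal T')$ is admissible. Condition (a) is clear, and $H_1(G\cup\mathcal T',A')=H/\Bbbk\beta=0$.

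Suppose that a component $\mathcal C$ of $\mathcal T'$ has no edge in $A'$. By (c) it shares an edge with $T$, which must be $ab$. By the case assumption, some $2$-chain on $\mathcal T'$ has boundary $ab$ plus a chain in $A'$. The restriction of this boundary to $\mathcal C$ is the single edge $ab$, which is not a cycle. This contradiction proves (c).

**Case 2: $\alpha$ is not a multiple of $\beta$.** Then $\beta=0$ and $\alpha\ne0$, so $ab\notin A$. Use the interval $[ab,T]$, and put $A'=A\cup\{ab\}$. We have $H_1(G\cup\mathcal T',A')=H/\Bbbk\alpha=0$.

Since $\beta=0$, some $2$-chain on $\mathcal T'$ has boundary $bv+va$ plus a chain in $A$. In particular, $v$ still lies in a triangle of $\mathcal T'$, which gives (a). A component of $\mathcal T'$ with no edge in $A'$ would have to contain $av$ or $bv$. The restriction of that boundary to it would be a nonzero cycle supported on these two edges, which is impossible. So (c) holds.

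In both cases $(A',\mathcal T')$ is admissible, and the chosen interval consists exactly of the faces removed from $(G\setminus A)\cup\mathcal T$. Induction completes the proof. ∎

## References

[AP] K. Adiprasito and Z. Patáková, *A higher-dimensional version of Fáry's theorem*, arXiv:2404.12265.

[BH] W. Bruns and J. Herzog, *Cohen–Macaulay Rings*, revised edition, Cambridge University Press, 1998.

[DGKM] A. M. Duval, B. Goeckner, C. J. Klivans and J. L. Martin, *A non-partitionable Cohen–Macaulay simplicial complex*, Adv. Math. 299 (2016); arXiv:1504.04279.

[FH] G. Fløystad and J. Herzog, *Gröbner bases of syzygies and Stanley depth*, J. Algebra 328 (2011); arXiv:1003.4495.

[G] A. M. Garsia, *Combinatorial methods in the theory of Cohen–Macaulay rings*, Adv. Math. 38 (1980).

[HJY] J. Herzog, A. Soleyman Jahan and S. Yassemi, *Stanley decompositions and partitionable simplicial complexes*, J. Algebraic Combin. 27 (2008).

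[HVZ] J. Herzog, M. Vladoiu and X. Zheng, *How to compute the Stanley depth of a monomial ideal*, J. Algebra 322 (2009).

[JV] M. Juhnke-Kubitzke and L. Venturello, *A balanced non-partitionable Cohen–Macaulay complex*, Algebr. Comb. 2 (2019); arXiv:1711.05529.

[K] L. Katthän, *Betti posets and the Stanley depth*, Arnold Math. J. 2 (2016).

[KY] M. T. Keller and S. J. Young, *Combinatorial reductions for the Stanley depth of $I$ and $S/I$*, arXiv:1702.00781.

[W] R. Woodroofe, *Partitionability is NP-complete*, arXiv:2610.27083.
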